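\documentclass[leqno]{article}
\usepackage[margin=100pt]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{remark}[equation]{Remark}
\setlist[enumerate,1]{label={(\roman*)}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\ca}{\check\alpha}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
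\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Parametric Geometry of Numbers for Semisimple Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By work of Schmidt--Summerer, Roy, Das--Fishman--Simmons--Urba\'nski and Solan, the successive minima of a lattice moving under a diagonal flow are classified, up to bounded error, by certain piecewise linear paths. We prove such a classification for every semisimple group over $\BQ$ and every $\BR$-diagonalizable flow. The cusp excursions of orbits are, up to a uniformly bounded error, exactly the paths in the Weyl chamber whose velocities come from a Weyl group orbit and change monotonically for the Bruhat order away from the walls. As an application we determine the possible successive minima of symmetric systems of linear forms.
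\end{abstract}

\section{Introduction}

Let $\Gamma$ be an arithmetic subgroup of a semisimple group $G$ over $\BQ$. Reduction theory attaches to each point of $\Gamma\backslash G(\BR)$ a \emph{height} $h$, which lies, up to a bounded error, in a Weyl chamber $\fa^+$ of a maximal $\BQ$-split torus. It records how far, and in which direction, the point lies in the cusps. For an $\BR$-diagonalizable one-parameter subgroup $a_t=\exp(tY)$, the path $t\mapsto h(ga_t)$ describes the coarse shape of a geodesic ray in the associated locally symmetric space. It also encodes how well a point of a real flag variety can be approximated by rational flags. A basic problem is to say which paths occur.

For $G=\SL_n$ the height is the vector of negative logarithms of the successive minima of a lattice, and this problem is the subject of the parametric geometry of numbers. For the flow attached to one linear form, Schmidt and Summerer found the necessary conditions in \cite{SS1} and \cite{SS2}, and Roy proved in \cite{Roy} that they are sufficient up to a bounded error. This was extended to systems of linear forms by Das, Fishman, Simmons and Urba\'nski \cite{DFSU}, to all diagonal flows in $\SL_n$ by Solan \cite{Solan}, and, for one linear form, to number fields by Po\"els and Roy \cite{PoelsRoy}. For general $G$, de Saxc\'e \cite{Saxce} related these paths to approximation on flag varieties and determined their asymptotic behaviour when $g$ is algebraic. To our knowledge the set of all paths has not been described for general $G$.

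In this article we solve this problem for all $G$, $\Gamma$ and $Y$. The group need not be split, and $Y$ may be singular or irrational and need not lie in a $\BQ$-split torus.

\paragraph{Templates}
Let $\alpha_i$ and $\omega_i$, for $i\in\Delta$, be the simple $\BQ$-roots and the fundamental weights. Let $Q\subset G(\BR)$ be the parabolic subgroup defined by $Y$. For $J\subset\Delta$ let $P_J$ be the intersection of the standard maximal $\BQ$-parabolic subgroups $P_i$ with $i\in J$. The finite set $\Omega_J=P_J(\BR)\backslash G(\BR)/Q$ is a quotient of the orbit of $Y$ under the real Weyl group and carries the Bruhat order. An element $\sigma$ of $\Omega=\Omega_\Delta$ has an image $\sigma_J$ in each $\Omega_J$ and a \emph{velocity} $v(\sigma)\in\fa$. If $G$ is split, then $\Omega$ is the Weyl group orbit of $Y$ and $v$ is its inclusion into $\fa$.

\begin{definition}[cf.\ Definition \ref{TemplateDef}]
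A \emph{template} is a continuous piecewise linear path $f\colon[0,\infty)\to\fa^+$ together with a step function $\sigma\colon[0,\infty)\to\Omega$ with the following property. As long as $\alpha_i(f)>0$ for all $i$ in a set $J$, the function $\sigma_J$ is non-decreasing, and $\omega_i(f')=\omega_i(v(\sigma))$ for $i\in J$.
\end{definition}

For $\SL_n$ these are essentially the templates of \cite{DFSU} and \cite{Solan}. They also resemble the Hecke paths which Kapovich and Millson \cite{KapovichMillson} attach to geodesics in Euclidean buildings.

\paragraph{The classification}
We prove:

\begin{theorem}[cf.\ Theorem \ref{Main}] \label{MainIntro}
There is a constant $C$, depending only on $G$, $Y$ and the normalization of $h$, such that:
\begin{enumerate}
\item For every $g\in G(\BR)$ there is a template $f$ with $|h(ga_t)-f(t)|\leq C$ for all $t\geq0$.
\item For every template $f$ there is a $g\in G(\BR)$ with $|h(ga_t)-f(t)|\leq C$ for all $t\geq0$.
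\end{enumerate}
\end{theorem}

So the possible cusp excursions depend only on root data, and they are invariant under rescaling (Corollary \ref{Dilation}). For $\Sp_{2n}$ we deduce that an $n\times n$ matrix has the successive minima of a symmetric matrix if and only if its minima are self-dual (Corollary \ref{Symmetric}). We do not make $C$ explicit, and we do not compute dimensions of the sets of $g$ in (ii), as is done for $\SL_n$ in \cite{DFSU} and \cite{Solan}.

The orbit in (ii) is obtained from infinitely many bounded corrections, and the difficulty is to keep their errors from adding up. We first replace the template by a discrete \emph{chain}. The chain is driven by a feedback rule: it rests on the $i$-th wall until its $i$-th coordinate has fallen a fixed amount behind that of the template, and only then copies the template's position. This rule tolerates bounded noise in its input, so it also proves (i). (Shifted templates are used for $\SL_n$ in \cite{Solan}.) We then follow the chain by an orbit. During one excursion from a wall the error stays bounded, because the height of a fixed parabolic subgroup is nearly concave and has only finitely many possible slopes. On a wall the error is reset using the mixing of the flow in a Levi subgroup. A maximum principle for the Cartan matrix combines these two facts into a uniform bound.

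\paragraph{Structure of the paper}
Section \ref{PrelimSec} collects what we need about heights and about the flow on real flag varieties. In Section \ref{TemplateSec} we show that both templates and orbits are \emph{guides}, and that every guide is close to a chain. In Section \ref{OrbitSec} we construct an orbit following a given chain and deduce the main result. Section \ref{AppSec} contains the applications.

\section{Heights and Positions} \label{PrelimSec}

\subsection{Notation}
We fix a connected semisimple group $G$ over $\BQ$, a maximal $\BQ$-split torus $S$, a maximal $\BR$-split torus $T\supset S$ and a minimal $\BQ$-parabolic subgroup $P_0\supset S$. The Lie algebras $\fa\subset\ft$ of $S(\BR)\subset T(\BR)$ are Euclidean spaces under the Killing form. We fix $Y\in\ft$ and put $a_t=\exp(tY)$. Every $\BR$-diagonalizable one-parameter subgroup is conjugate to one of this form.

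Let $\alpha_i$, for $i\in\Delta=\{1,\dots,r\}$, be the simple roots of $S$ in $P_0$, and let $\fa^+\subset\fa$ be the closed chamber they define. Let $\ca_i\in\fa$ be the vector with $\alpha_i=\langle\ca_i,\cdot\rangle$, and define linear forms $\omega_i$ by $x=\sum_i\omega_i(x)\ca_i$. For $i\neq j$ we have $\alpha_i(\ca_j)\leq0$, and we call $i$ and $j$ \emph{neighbours} if this number is negative. Connected components of subsets of $\Delta$ are taken for this relation. Let $\rho\in\fa$ be given by $\alpha_i(\rho)=1$ for all $i$. Then $\omega_i(\rho)>0$.

For $J\subset\Delta$ let $P_J=N_JM_J$ be the standard parabolic subgroup whose Levi factor $M_J$ has the simple roots $\alpha_j$ with $j\notin J$. So $P_\Delta=P_0$ and $P_\emptyset=G$. We write $i$ for $\{i\}$ in subscripts. The isotropic $\BQ$-simple factors of $M_J$ correspond to the components of $\Delta\setminus J$. Let $\fa_J\subset\fa$ be the common kernel of the $\alpha_j$ with $j\notin J$, let $A_J=\exp(\fa_J)$, and let $\pr_J\colon\ft\to\fa_J$ be the orthogonal projection. For $i\in J$ we have $\omega_i\circ\pr_J=\omega_i$ on $\fa$.

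\begin{lemma} \label{Compare}
Let $x\in\fa$ and $\lambda\geq0$. If every $j\in\Delta$ satisfies $\omega_j(x)\leq\lambda\omega_j(\rho)$ or $\alpha_j(x)\leq\lambda$, then $\omega_j(x)\leq\lambda\omega_j(\rho)$ for all $j$.
\end{lemma}
\begin{proof}
Subtracting $\lambda\rho$, we may assume $\lambda=0$. Let $x_+$ be the sum of the terms $\omega_j(x)\ca_j$ with $\omega_j(x)>0$. The hypothesis gives $\langle x,x_+\rangle\leq0$. Since distinct $\ca_j$ have non-positive products, $\langle x-x_+,x_+\rangle\geq0$. Hence $x_+=0$.
\end{proof}

From now on, $O(1)$ denotes a quantity bounded only in terms of $G$, $Y$ and the choices made in this section.

\subsection{Heights}
We fix a maximal compact subgroup $K\subset G(\BR)$ whose Lie algebra is orthogonal to $\ft$, and a compact open subgroup $K_f\subset G(\BA_f)$ with $G(\BA_f)=P_0(\BA_f)K_f$. The group $G(\BQ)$ is embedded diagonally in $G(\BA)$, and $G(\BR)$ is embedded as the archimedean factor. We write $g_\infty$ for the real component of $g\in G(\BA)$.

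Let $H_J\colon P_J(\BA)\to\fa_J$ be the usual homomorphism defined by the absolute values of rational characters. It is trivial on $P_J(\BQ)$ and on unipotent elements, and $H_J(\exp X)=\pr_JX$ for $X\in\ft$. We define $H\colon G(\BA)\to\fa$ by $H(pk)=H_\Delta(p)$ for $p\in P_0(\BA)$ and $k\in KK_f$. Then $H_J=\pr_J\circ H$ on $P_0(\BA)$, and $\omega_i\circ H$ is left invariant under $P_i(\BQ)$. If $b$ ranges over a compact set, then $H(gb)-H(g)$ is bounded uniformly in $g$.

Let $V_J$ be the exterior power of $\Lie G(\BR)$ of degree $\dim N_J$, with the $K$-invariant Euclidean norm coming from the Killing form and the Cartan involution. The element $Y$ acts on it by a self-adjoint operator. Let $\xi_J\in V_J$ be a unit vector representing $\Lie N_J(\BR)$. The stabilizer of $\BR\xi_J$ is $P_J(\BR)$, and there are constants $d_i>0$ with
\begin{equation} \label{HeightFormula}
\omega_i(H(ga_t))-\omega_i(H(g))=-\frac1{d_i}\log\frac{\|a_{-t}g_\infty^{-1}\xi_i\|}{\|g_\infty^{-1}\xi_i\|}.
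\end{equation}
In particular $t\mapsto H(ga_t)$ is Lipschitz, uniformly in $g$.

\begin{definition}
The \emph{height} $h(g)\in\fa$ of $g\in G(\BA)$ is given by
\[\omega_i(h(g))=\sup_{\gamma\in G(\BQ)}\omega_i(H(\gamma g)).\]
We call $g$ \emph{$R$-reduced} if $\alpha_i(H(g))\geq-R$ for all $i$.
\end{definition}

The restriction of $h$ to $G(\BR)$ is invariant under $G(\BQ)\cap K_f$, and so is invariant up to a bounded error under any arithmetic subgroup. We use reduction theory in the following form, see \cite{Borel} and \cite{Godement}.

\begin{proposition} \label{Reduction}
\begin{enumerate}
\item There is an $R_0$ such that every coset $G(\BQ)g$ contains an $R_0$-reduced element.
\item For every $R$ there is an $R'$ such that every $R$-reduced $g$ satisfies $|h(g)-H(g)|\leq R'$. If moreover $\gamma\in G(\BQ)$ is such that $\gamma g$ is $R$-reduced, and $\alpha_i(H(g))>R'$, then $\gamma\in P_i(\BQ)$.
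\end{enumerate}
\end{proposition}

For (ii), recall that $\omega_i(H(\gamma g))\leq\omega_i(sH(g))+O(1)$ if $\gamma$ lies in the Bruhat cell of an element $s$ of the rational Weyl group. The form $\omega_i-\omega_i\circ s$ is a non-negative combination of simple roots, in which $\alpha_i$ occurs unless $\gamma\in P_i(\BQ)$.

\subsection{Positions}
Let $Z$ be the centralizer of $Y$ in $G(\BR)$, and let
\[U=\{u\mid \lim_{t\to\infty}a_tua_{-t}=1\},\qquad U^-=\{u\mid \lim_{t\to\infty}a_{-t}ua_t=1\},\qquad Q=ZU^-.\]
So $U$ is the group expanded by the flow $g\mapsto ga_t$. The multiplication map $U\times Q\to G(\BR)$ is an open embedding. Let $W$ and $W_J$ be the real Weyl groups of $T$ in $G$ and in $M_J$.

\begin{definition}
A \emph{$J$-position} is an element of $\Omega_J=P_J(\BR)\backslash G(\BR)/Q$. We write $\sigma\leq\tau$ if $\sigma$ is contained in the closure of $\tau$. We put $\Omega=\Omega_\Delta$ and denote the order preserving projection $\Omega\to\Omega_J$ by $\sigma\mapsto\sigma_J$.
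\end{definition}

By the Bruhat decomposition every position contains an element $w$ of the normalizer of $T$ in $K$, and $w\mapsto\Ad(w)Y$ identifies $\Omega_J$ with $W_J\backslash WY$. For each $\sigma\in\Omega$ we fix such an element $w_\sigma$ and put
\[X_\sigma=\Ad(w_\sigma)Y,\qquad v(\sigma)=\pr_\Delta X_\sigma\in\fa.\]
Then $|v(\sigma)|\leq|Y|$, and $\omega_i(v(\sigma))$ depends only on $\sigma_i$. The Iwasawa decomposition of $Z$ gives
\begin{equation} \label{IwasawaZ}
Z=(Z\cap w_\sigma^{-1}P_0(\BR)w_\sigma)\,(K\cap Z).
\end{equation}

\begin{remark} \label{Deodhar}
The order on $\Omega_J$ is the Bruhat order, with the dominant element of $WY$ as its minimum \cite[\S3]{BorelTits}. By Deodhar's criterion \cite[\S2.6]{BB}, we have $\sigma_J\leq\tau_J$ if and only if $\sigma_i\leq\tau_i$ for all $i\in J$. We use this only in Section \ref{AppSec}.
\end{remark}

For $D\subset\Delta$ and $\sigma\in\Omega$, the double coset $\sigma_D$ contains a unique dense element $\sigma^D$ of $\Omega$. It corresponds to the element of $W_DX_\sigma$ which is antidominant for $M_D$. So $\sigma\leq\sigma^D$ and $(\sigma^D)_D=\sigma_D$.

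\begin{lemma} \label{Positions}
Let $\sigma,\tau\in\Omega$ and $D\subset\Delta$.
\begin{enumerate}
\item If $\sigma_i\leq\tau_i$, then $\omega_i(v(\sigma))\geq\omega_i(v(\tau))$.
\item We have $\alpha_j(v(\sigma^D))\leq0$ for all $j\notin D$.
\item Let $J\subset\Delta$ and $E=J\cap D$. Assume that $J\setminus E$ is a union of components of $\Delta\setminus E$ and that $\alpha_j(v(\sigma^D))=0$ for all $j\in J\setminus E$. Then $(\sigma^D)_E\leq\tau_E$ implies $(\sigma^D)_J\leq\tau_J$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The vector $w_\tau^{-1}\xi_i$ is an eigenvector of $Y$ with eigenvalue $d_i\omega_i(v(\tau))$. The sum of the eigenspaces with at least this eigenvalue is stable under $Q$. So it contains $g^{-1}\xi_i$ for all $g$ in the closure of $\tau_i$, and in particular for $g=w_\sigma$.

(ii) Put $X=X_{\sigma^D}$ and let $\alpha$ be a positive root of $S$ in $M_D$. The determinant of $M_\Delta$ on the root space of $\alpha$ is a rational character. Hence $\alpha(v(\sigma^D))$ is the average of the eigenvalues of $X$ on this root space. These eigenvalues are non-positive.

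(iii) By the proof of (ii), the element $X$ centralizes the root spaces of all $\pm\alpha$ supported on $J\setminus E$. So it centralizes the simple factors of $M_E$ which correspond to the components of $J\setminus E$. Therefore $W_EX=W_JX$, which means that the double cosets $(\sigma^D)_E$ and $(\sigma^D)_J$ coincide. Since $P_E(\BR)/P_J(\BR)$ is compact, we have $\overline{\tau_E}=P_E(\BR)\overline{\tau_J}$. So if $(\sigma^D)_E\leq\tau_E$, then $\overline{\tau_J}$ meets $(\sigma^D)_E=(\sigma^D)_J$ and hence contains it.
\end{proof}

\subsection{The flow on flag varieties}
We fix $J\subset\Delta$ and let $a_t$ act by right multiplication on the compact space $P_J(\BR)\backslash G(\BR)$. For $\sigma\in\Omega$ let $\Phi_{\sigma_J}$ be the image of $w_\sigma Z$ in this space. It depends only on $\sigma_J$, consists of fixed points, and is compact by \eqref{IwasawaZ}. The next lemma was proved for Grassmannians in \cite{Solan}.

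\begin{lemma} \label{Flow}
\begin{enumerate}
\item Every orbit converges to a point of some $\Phi_\sigma$ as $t\to-\infty$ and to a point of some $\Phi_{\sigma'}$ as $t\to\infty$. If the orbit is not a fixed point, then $\sigma<\sigma'$.
\item There are neighbourhoods $\cN_\sigma$ of the $\Phi_\sigma$, for $\sigma\in\Omega_J$, such that $y\in\cN_\sigma$ and $ya_t\in\cN_\tau$ with $t\geq0$ imply $\sigma\leq\tau$.
\item If $J=\{i\}$, these can be chosen such that for all $\sigma\in\Omega$, all $g\in G(\BA)$ with $P_i(\BR)g_\infty\in\cN_{\sigma_i}$ and all $t\in\BR$,
\[\omega_i(H(ga_t))\leq\omega_i(H(g))+t\,\omega_i(v(\sigma))+O(1).\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The limits exist by the Bruhat decompositions for the parabolic subgroups $ZU$ and $ZU^-$. The orbit lies in the image of $\sigma'$, so $\sigma\leq\sigma'$. The embedding $P_J(\BR)g\mapsto\BR g^{-1}\xi_J$ into the projective space of $V_J$ maps each $\Phi_\sigma$ into a single eigenspace of $Y$. The two limits of a non-fixed point lie in different eigenspaces, so $\sigma\neq\sigma'$.

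(ii) Otherwise there are $\sigma\not\leq\tau$, points $y_n\to\Phi_\sigma$ and times $t_n\geq0$ with $y_na_{t_n}\to\Phi_\tau$. We choose such data with $\sigma$ maximal. Let $\cN$ be a compact neighbourhood of $\Phi_\sigma$ which meets no other $\Phi_{\sigma'}$, and let $s_n\leq t_n$ be the first time at which the orbit of $y_n$ reaches $\partial\cN$. We may assume that $y_na_{s_n}$ converges to a point $y\in\partial\cN$. As $y$ is not fixed, both $s_n$ and $t_n-s_n$ tend to infinity. So the backward orbit of $y$ stays in $\cN$, and by (i) the forward orbit of $y$ converges to $\Phi_{\sigma'}$ for some $\sigma'>\sigma$. If $s_n'\leq t_n-s_n$ tends to infinity slowly enough, then $y_na_{s_n+s_n'}\to\Phi_{\sigma'}$. Since $\sigma'\not\leq\tau$, this contradicts the maximality of $\sigma$.

(iii) If $\cN_{\sigma_i}$ is small, then the component of $g_\infty^{-1}\xi_i$ in the eigenspace with eigenvalue $d_i\omega_i(v(\sigma))$ has norm at least $\frac12\|g_\infty^{-1}\xi_i\|$. Now apply \eqref{HeightFormula}.
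\end{proof}

\section{Templates, Guides and Chains} \label{TemplateSec}

\subsection{Templates and guides}

\begin{definition} \label{TemplateDef}
A \emph{template} consists of a continuous map $f\colon[0,\infty)\to\fa^+$ and a map $\sigma\colon[0,\infty)\to\Omega$ satisfying the following conditions:
\begin{enumerate}
\item There is a locally finite partition of $[0,\infty)$ into intervals $[s,s')$ on each of which $f$ is affine and $\sigma$ is constant.
\item Let $J\subset\Delta$ and let $I$ be an interval on which $\alpha_i(f)>0$ for all $i\in J$. Then $\sigma(t)_J$ is non-decreasing on $I$, and for $i\in J$ and $t\in I$ the right derivative of $\omega_i(f)$ at $t$ is $\omega_i(v(\sigma(t)))$.
\end{enumerate}
We usually omit $\sigma$ from the notation.
\end{definition}

We also need an approximate version of this notion.

\begin{definition} \label{GuideDef}
Let $c\geq0$. A \emph{$c$-guide} consists of maps $f\colon[0,\infty)\to\fa$ and $\sigma\colon[0,\infty)\to\Omega$ satisfying the following conditions:
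\begin{enumerate}
\item For all $i$, $s$ and $t$ we have $\alpha_i(f(t))\geq-c$ and $|f(t)-f(s)|\leq c(1+|t-s|)$.
\item Let $J\subset\Delta$ and let $I$ be an interval on which $\alpha_i(f)>c$ for all $i\in J$. Then $\sigma(t)_J$ is non-decreasing on $I$, and for $i\in J$ and all $s,t\in I$, in either order,
\begin{equation} \label{Supergradient}
\omega_i(f(t)-f(s))\leq(t-s)\,\omega_i(v(\sigma(s)))+c.
\end{equation}
\end{enumerate}
\end{definition}

\begin{lemma} \label{TemplateGuide}
Every template is a $|Y|$-guide.
\end{lemma}
\begin{proof}
In the interior of an interval of the partition, the set $J$ of those $i$ with $\alpha_i(f)>0$ is constant and $f'=\pr_Jv(\sigma)$. So $f$ is $|Y|$-Lipschitz. By Lemma \ref{Positions} (i), the function $\omega_i(f)$ is concave on every interval on which $\alpha_i(f)>0$. This gives \eqref{Supergradient}.
\end{proof}

\begin{proposition} \label{OrbitGuide}
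There is a constant $c$ such that for every $g\in G(\BR)$ the path $f(t)=h(ga_t)$ is part of a $c$-guide.
\end{proposition}
\begin{proof}
Condition (i) follows from Proposition \ref{Reduction} and \eqref{HeightFormula}.

For $\sigma\in\Omega$ we choose an open neighbourhood $\cN'_\sigma$ of $\Phi_\sigma$ in $P_0(\BR)\backslash G(\BR)$ which for every $J$ maps into the neighbourhood $\cN_{\sigma_J}$ of Lemma \ref{Flow}. By Lemma \ref{Flow} (i) and compactness, there is an $l>0$ such that every orbit segment of length $l$ in $P_0(\BR)\backslash G(\BR)$ meets some $\cN'_\sigma$.

For $n\geq0$ we choose $\gamma_n\in G(\BQ)$ such that $\gamma_nga_{nl}$ is $R_0$-reduced. Then $\gamma_nga_t$ is $O(1)$-reduced for $t\in[nl,(n+1)l]$, and so $f(t)=H(\gamma_nga_t)+O(1)$ for these $t$. We choose $s_n\in[nl,(n+1)l]$ and $\sigma_n\in\Omega$ with $P_0(\BR)\gamma_nga_{s_n}\in\cN'_{\sigma_n}$, and put $\sigma(t)=\sigma_n$ for $t\in[nl,(n+1)l)$.

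Let $I$ and $J$ be as in Definition \ref{GuideDef} (ii), with $c$ large. If $(n+1)l\in I$, then Proposition \ref{Reduction} (ii), applied at this time, gives $\gamma_{n+1}\gamma_n^{-1}\in P_J(\BQ)$. So the coset $P_J(\BQ)\gamma_n$ is the same for all $n$ such that $[nl,(n+1)l)$ meets $I$. As the $s_n$ are non-decreasing, Lemma \ref{Flow} (ii) shows that $\sigma(t)_J$ is non-decreasing on $I$. Moreover, for any such $n$ and $i\in J$ we have $\omega_i(f(t))=\omega_i(H(\gamma_nga_t))+O(1)$ on all of $I$. Lemma \ref{Flow} (iii), applied to $\gamma_nga_{s_n}$, now gives \eqref{Supergradient} for $s\in I\cap[nl,(n+1)l)$, since $|s-s_n|\leq l$.
\end{proof}

\subsection{Chains} \label{ChainSS}
We fix a non-decreasing function $\theta\colon[0,\infty)\to[1,\infty)$.

\begin{definition} \label{ChainDef}
A \emph{$\theta$-chain} is a sequence of points $F_n\in\fa^+$, positions $\sigma_n\in\Omega$, subsets $J_n\subset\Delta$ and durations $\tau_n$, for $n\geq0$, such that:
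\begin{enumerate}
\item $F_{n+1}=\pr_{J_n}(F_n+\tau_nv(\sigma_n))$.
\item $(\sigma_n)_{J_n}\leq(\sigma_{n+1})_{J_n}$.
\item Every component of $\Delta\setminus J_n$ contains a $j$ with $\alpha_j(v(\sigma_n))\neq0$.
\item $\tau_n\geq\theta(|F_n-\pr_{J_n}F_n|)$.
\end{enumerate}
We write $t_n=\tau_0+\dots+\tau_{n-1}$.
\end{definition}

\begin{proposition} \label{Approx}
For every $c$ there is a constant $C$, depending on $c$ and $\theta$, with the following property. For every $c$-guide $(f,\sigma)$ there are a $\theta$-chain with all $\tau_n\leq C$ and a template $F$ such that $F(t_n)=F_n$ for all $n$ and $|F(t)-f(t)|\leq C$ for all $t$.
\end{proposition}

We prove this in the remainder of the subsection. Let $\pi\colon\fa\to\fa^+$ be the nearest point projection. It is piecewise linear and $1$-Lipschitz, and
\begin{equation} \label{KKT}
\pi(x)=x+\sum_j\mu_j(x)\ca_j,\qquad\mu_j(x)\geq0,\qquad\mu_j(x)\,\alpha_j(\pi(x))=0.
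\end{equation}

\begin{lemma} \label{Multiplier}
For $x\in\fa^+$ and $v\in\fa$, the function $s\mapsto\mu_j(x+sv)$ is non-decreasing on $[0,\infty)$.
\end{lemma}
\begin{proof}
Let $0\leq s<t$. The point $y=(1-s/t)x+(s/t)\pi(x+tv)$ lies in $\fa^+$ and satisfies $\omega_j(y-x-sv)=(s/t)\mu_j(x+tv)\geq0$. By \eqref{KKT}, Lemma \ref{Compare} applies to $\pi(x+sv)-y$ with $\lambda=0$. It gives $\mu_j(x+sv)\leq(s/t)\mu_j(x+tv)$.
\end{proof}

We define $L_0=0$ and $L_{k+1}=L_k+\theta(|Y|L_k)$, and put $L=L_{r+1}$. We choose $\ell\geq c$ such that $|\omega_i(x)|\leq\ell$ for all $i$ and all $x\in\fa$ with $|x|\leq c(1+L)+|Y|L$. Finally we put
\[B_0=2|\Omega|\ell,\qquad B=B_0+2\ell,\qquad\Lambda=c+1+B\max_i\sum_j|\alpha_i(\ca_j)|.\]

\begin{construction} \label{ChainCons}
We construct $F$ and the chain together. Wherever $F$ is defined we write
\[e(t)=F(t)-f(t)+\Lambda\rho,\qquad e_i(t)=\omega_i(e(t)).\]
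We start with $F(0)=\pi(f(0)-\Lambda\rho)$. Given $t_n$ and $F_n=F(t_n)$, we put
\[D_n=\{i\in\Delta\mid\alpha_i(F_n)>0\text{ or }e_i(t_n)\leq0\},\qquad\sigma_n=\sigma(t_n)^{D_n}.\]
By Lemma \ref{Multiplier}, the sets $J_n(s)=\{j\mid\mu_j(F_n+sv(\sigma_n))=0\}$ decrease with $s$. So there is a $k\in\{0,\dots,r\}$ with $J_n(L_k)=J_n(L_{k+1})$. We let $J_n$ be this set, and put $\tau_n=L_{k+1}$ and
\[F(t_n+s)=\pi(F_n+sv(\sigma_n))\qquad(0\leq s\leq\tau_n).\]
\end{construction}

The path $F$ is $|Y|$-Lipschitz, and each $e_i$ varies by at most $\ell$ on $[t_n,t_{n+1}]$. By \eqref{KKT},
\begin{equation} \label{Push}
\omega_i(F_{n+1}-F_n)\geq\tau_n\,\omega_i(v(\sigma_n)),\qquad\text{with equality if }\alpha_i(F_{n+1})>0.
\end{equation}

\begin{lemma} \label{Outside}
Let $j\notin D_n$. Then $\alpha_j(F_{n+1})=0$. If moreover $j\in J_n$, then $\alpha_j(v(\sigma_n))=0$ and all neighbours of $j$ lie in $J_n$.
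\end{lemma}
\begin{proof}
If $j\notin J_n$, this follows from \eqref{KKT}. Let $j\in J_n$ and write $\mu_k=\mu_k(F_n+\tau_nv(\sigma_n))$. Since $\alpha_j(F_n)=0$,
\[0\leq\alpha_j(F_{n+1})=\tau_n\alpha_j(v(\sigma_n))+\sum_{k\notin J_n}\mu_k\alpha_j(\ca_k).\]
By Lemma \ref{Positions} (ii) every term on the right is non-positive. So they all vanish.
\end{proof}

The next lemma says that the chain consults the guide in the coordinate $i$ only when the guide is far from the $i$-th wall.

\begin{lemma} \label{Feedback}
On $[t_n,t_{n+1}]$ we have $e_j\geq-B$ for all $j\in\Delta$, and we have $e_i\leq B$ and $\alpha_i(f)>c$ for all $i\in D_n$.
\end{lemma}
\begin{proof}
We use induction on $n$. Let $i\in D_n$, and let $a\leq n$ be minimal such that $i$ lies in $D_a,\dots,D_n$. We claim that
\begin{equation} \label{Birth}
-\ell\leq e_i(t_a)\leq0.
\end{equation}
If $a=0$, then \eqref{KKT} and $i\in D_0$ give $e_i(0)=0$. If $a>0$, then $i\notin D_{a-1}$, so $e_i(t_{a-1})>0$, and this gives the first inequality. Moreover $\alpha_i(F_a)=0$ by Lemma \ref{Outside}, so $i\in D_a$ gives the second.

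Next we claim that for $a\leq b\leq n$,
\begin{equation} \label{Riemann}
\Bigl|\omega_i(f(t_n)-f(t_b))-\sum_{m=b}^{n-1}\tau_m\,\omega_i(v(\sigma_m))\Bigr|\leq B_0.
\end{equation}
We may assume $b<n$. By induction $\alpha_i(f)>c$ on $[t_b,t_n]$. So the positions $(\sigma_m)_i=\sigma(t_m)_i$ for $b\leq m<n$ are non-decreasing, and they form at most $|\Omega|$ blocks of equal terms. Consider one block $p\leq m\leq q$. Applying \eqref{Supergradient} to $t_p$ and $t_q$ in both orders shows that $[t_p,t_q]$ contributes at most $c$ to \eqref{Riemann}. The interval $[t_q,t_{q+1}]$ contributes at most $\ell$. This proves \eqref{Riemann}.

Now \eqref{Push}, \eqref{Birth} and \eqref{Riemann} with $b=a$ give $e_i(t_n)\geq-\ell-B_0$. For the upper bound, let $b\in[a,n]$ be maximal with $e_i(t_b)\leq0$. For $b<m\leq n$ we then have $\alpha_i(F_m)>0$, because $i\in D_m$. So equality holds in \eqref{Push} between $t_b$ and $t_n$, and \eqref{Riemann} gives $e_i(t_n)\leq B_0$.

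For $j\notin D_n$ we have $e_j(t_n)>0$. So all the stated bounds on the $e_j$ hold on $[t_n,t_{n+1}]$. For $i\in D_n$ they imply $\alpha_i(e)\leq B\sum_j|\alpha_i(\ca_j)|$ on this interval. Hence $\alpha_i(f)=\alpha_i(F)+\Lambda-\alpha_i(e)>c$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Approx}]
For $j\in D_n$ we have $e_j(t_n)\leq B$. For $j\notin D_n$ we have $\alpha_j(e(t_n))=\Lambda-\alpha_j(f(t_n))\leq\Lambda+c$. So Lemma \ref{Compare} bounds all $e_j(t_n)$ from above, and Lemma \ref{Feedback} bounds them from below. As $\tau_n\leq L$, the difference $F-f$ is bounded in terms of $c$ and $\theta$.

We check the conditions of Definition \ref{ChainDef}. Condition (i) follows from \eqref{KKT}. For (iv), note that $F(t_n+L_k)\in\fa_{J_n}$, so that $|F_n-\pr_{J_n}F_n|\leq|Y|L_k$.

For (iii), let $\Sigma$ be a component of $\Delta\setminus J_n$, and let $x=\sum_{j\in\Sigma}\mu_j\ca_j\neq0$, with $\mu_j$ as in the proof of Lemma \ref{Outside}. Then
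\[0=\langle F_{n+1},x\rangle=\langle F_n,x\rangle+\tau_n\langle v(\sigma_n),x\rangle+|x|^2.\]
Since $\langle F_n,x\rangle\geq0$, we get $\langle v(\sigma_n),x\rangle<0$, and (iii) follows.

For (ii), put $E=J_n\cap D_n$. By Lemma \ref{Feedback} and Definition \ref{GuideDef} (ii),
\[(\sigma_n)_E=\sigma(t_n)_E\leq\sigma(t_{n+1})_E\leq(\sigma_{n+1})_E.\]
By Lemma \ref{Outside}, the set $J_n\setminus E$ is a union of components of $\Delta\setminus E$, and $\alpha_j(v(\sigma_n))=0$ for all $j$ in it. So Lemma \ref{Positions} (iii) gives (ii).

Finally, we equip $F$ with the position $\sigma_n$ on $[t_n,t_{n+1})$. If $\alpha_i(F(t))>0$ for some $t$ in this interval, then $\mu_i$ vanishes for slightly later times, and so $\omega_i(F)$ has right derivative $\omega_i(v(\sigma_n))$ at $t$. If $\alpha_i(F_{n+1})>0$ for all $i\in J$, then $J\subset J_n$, and so $(\sigma_n)_J\leq(\sigma_{n+1})_J$. Thus $F$ is a template.
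\end{proof}

\section{Orbits Following a Chain} \label{OrbitSec}

\subsection{Returning to a compact set}
We use the following standard facts about a connected reductive $\BQ$-group $M$, see \cite[Chapters 4, 5 and 7]{PR}. The group $M(\BQ)$ is dense in $M(\BR)$, and $M$ has finite class number. If $M$ is anisotropic, then its arithmetic and adelic quotients are compact. The proof of the next lemma is Margulis' thickening argument, as in \cite{KM}.

\begin{lemma} \label{Return}
Let $J\subset\Delta$ and $\sigma\in\Omega$ be such that every component of $\Delta\setminus J$ contains a $j$ with $\alpha_j(v(\sigma))\neq0$. Then there is a compact set $\cC\subset M_J(\BA)$ with the following property. For every compact set $\cD\subset M_J(\BA)$ and every neighbourhood $\cV$ of $1$ in $M_J(\BR)\cap w_\sigma Uw_\sigma^{-1}$, there is a $\tau_0$ such that for all $\tau\geq\tau_0$ and $m\in\cD$ some $u\in\cV$ satisfies
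\[m\,u\exp(\tau X_\sigma)\in M_J(\BQ)A_J\,\cC.\]
\end{lemma}
\begin{proof}
There is a compact open set $\Xi\subset M_J(\BA_f)$ with $M_J(\BA)=M_J(\BQ)(M_J(\BR)^\circ\times\Xi)$. So we may assume that $\cD\subset M_J(\BR)^\circ\times\Xi$. The group $M_J(\BR)^\circ$ is an almost direct product $A_JG_0G_1\cdots G_s$. Here $G_0$ comes from the largest connected normal anisotropic subgroup of $M_J$, and the other $G_k$ come from the isotropic $\BQ$-simple factors. We choose arithmetic subgroups $\Gamma_k\subset G_k$ with $\Gamma_k\Xi=\Xi$. It suffices to prove the analogous statement on each $\Gamma_k\backslash G_k$, for the component $X_k$ of $X_\sigma$ in $\Lie G_k$. The space $\Gamma_0\backslash G_0$ is compact.

Let $k\geq1$. Since $\alpha_j(v(\sigma))=\langle X_\sigma,\ca_j\rangle$, the hypothesis gives $X_k\neq0$. After dividing $G_k$ by its maximal compact normal subgroup, the lattice $\Gamma_k$ is irreducible, and so the flow $\exp(\tau X_k)$ is mixing by the Howe--Moore theorem \cite[Theorem 2.2.20]{Zimmer}. We fix a non-empty relatively compact open set $O\subset\Gamma_k\backslash G_k$, and a compact neighbourhood $\mathcal W$ of $1$ in the parabolic subgroup of $G_k$ which this flow does not expand. Let $\cV_k$ be a neighbourhood of $1$ in the expanded subgroup. For $m$ in a compact set, each of the sets $m\cV_k\mathcal W$ contains one of finitely many non-empty open sets. So for large $\tau$, uniformly in $m$, there are $u\in\cV_k$ and $q\in\mathcal W$ with $\Gamma_kmuq\exp(\tau X_k)\in O$. The elements $\exp(-\tau X_k)q\exp(\tau X_k)$ with $\tau\geq0$ and $q\in\mathcal W$ are bounded. Hence $\Gamma_kmu\exp(\tau X_k)$ lies in a compact set depending only on $O$ and $\mathcal W$.
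\end{proof}

\subsection{One step of a chain}
For each $J$ we fix a compact set $\cC_J\subset M_J(\BA)$ which satisfies Lemma \ref{Return} for all $\sigma$ to which that lemma applies. We put
\[\cE_{J,\sigma}=\cC_J\,w_\sigma(K\cap Z)K_f.\]
This is a compact subset of $G(\BA)$ whose real components lie in $\sigma_J$.

\begin{lemma} \label{Switch}
There are a compact neighbourhood $\cO$ of $1$ in $G(\BR)$ and compact sets $\cU\subset U$, $\cQ\subset(K\cap Z)U^-$ and $\mathcal P\subset P_0(\BA)$ with the following property. If $\sigma_J\leq\sigma'_J$ and $y\in\cE_{J,\sigma}\cO$, then there are $\gamma\in M_J(\BQ)$ and $u\in\cU$ with
\[\gamma yu\in\mathcal Pw_{\sigma'}\cQ K_f.\]
\end{lemma}
\begin{proof}
There are only finitely many triples $(J,\sigma,\sigma')$, so we may fix one. Put $w=w_{\sigma'}$. If $x\in G(\BR)$ lies in the closure of $\sigma'_J$, then its neighbourhood $xUQ$ meets $\sigma'_J$, and so $x\in P_J(\BR)wQU$. This set is open. Hence it contains the real components of $\cE_{J,\sigma}\cO$ if $\cO$ is small.

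Since $P_0(\BR)wQU$ is open and $M_J(\BQ)$ is dense in $M_J(\BR)$, we have
\[P_J(\BR)wQU=M_J(\BQ)\cdot P_0(\BR)wQU.\]
The right hand side is covered by the open sets $\gamma^{-1}pwO_1O_2$, where $O_1\subset Q$ and $O_2\subset U$ are open and relatively compact. Finitely many of these cover the real components of $\cE_{J,\sigma}\cO$. So we can arrange $(\gamma yu)_\infty=pwq$, with $\gamma$ in a finite set and with $u$, $p$ and $q$ in compact sets. By \eqref{IwasawaZ} we can move a bounded factor from $q$ to $p$ so that $q\in(K\cap Z)U^-$. The finite component of $\gamma y$ is bounded, and so lies in $\mathcal P_fK_f$ for a compact set $\mathcal P_f\subset P_0(\BA_f)$.
\end{proof}

We fix such sets, with $1\in\cQ$ and with $\cU$ a neighbourhood of $1$ in $U$. We say that $g\in G(\BA)$ is \emph{of type $\sigma$} if $g\in P_0(\BA)w_\sigma\cQ K_f$. From now on $O(1)$ may also depend on these choices.

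\begin{proposition} \label{Step}
There are a constant $c_1$ and a non-decreasing function $\Theta$ with the following property. Let $J$ and $\sigma$ be as in Lemma \ref{Return}, let $\sigma_J\leq\sigma'_J$, let $g$ be of type $\sigma$, and let $\tau\geq\Theta(|H(g)-\pr_JH(g)|)$. Then there are $\gamma\in P_J(\BQ)$ and $u,u'\in\cU$ such that $g'=\gamma g\,u\,a_\tau u'$ is of type $\sigma'$ and
\[|H(g')-\pr_J(H(g)+\tau v(\sigma))|\leq c_1.\]
\end{proposition}
\begin{proof}
Write $w=w_\sigma$ and $g=pwq\kappa$ with $p\in P_0(\BA)$, $q\in\cQ$ and $\kappa\in K_f$. Then $H(g)=H(p)+O(1)$.

For $u_0\in U$ near $1$ there are unique $u\in U$ and $q'\in Q$ with $qu=u_0q'$. As $u_0\to1$ we have $u\to1$ and $q'\to q$, uniformly in $q\in\cQ$. Since $\cQ\subset(K\cap Z)U^-$, there is a neighbourhood $\cV_0$ of $1$ in $U$ such that for $u_0\in\cV_0$ and all large $\tau$ we have $u\in\cU$ and $a_{-\tau}q'a_\tau\in(K\cap Z)\cO$. With $u_1=wu_0w^{-1}$ we then get
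\begin{equation} \label{Flowed}
g\,u\,a_\tau\in p\,u_1\exp(\tau X_\sigma)\cdot w(K\cap Z)K_f\cO.
\end{equation}

Write $p=nm$ with $n\in N_J(\BA)$ and $m\in(P_0\cap M_J)(\BA)$. The kernel of $H$ on $(P_0\cap M_J)(\BA)$ is compact modulo rational points. So $m\in M_J(\BQ)A_J\cD$ for a compact set $\cD$ depending only on a bound for $|H(g)-\pr_JH(g)|$. If $\tau$ is large in terms of this bound, Lemma \ref{Return} gives $u_1\in M_J(\BR)\cap w\cV_0w^{-1}$ and $\gamma_1\in M_J(\BQ)$ with
\[\gamma_1\,p\,u_1\exp(\tau X_\sigma)\in n_1a\,\cC_J,\qquad n_1\in N_J(\BA),\quad a\in A_J.\]
This requirement on $\tau$ defines $\Theta$. Applying $H_J$ gives $\log a=\pr_J(H(g)+\tau v(\sigma))+O(1)$.

By \eqref{Flowed} we now have $\gamma_1gua_\tau=n_1ay$ with $y\in\cE_{J,\sigma}\cO$. Lemma \ref{Switch} gives $\gamma_2\in M_J(\BQ)$ and $u'\in\cU$ with $\gamma_2yu'\in\mathcal Pw_{\sigma'}\cQ K_f$. As $\gamma_2$ normalizes $N_J$ and commutes with $a$, the element $g'=\gamma_2\gamma_1gua_\tau u'$ lies in $N_J(\BA)\,a\,\mathcal Pw_{\sigma'}\cQ K_f$. So it is of type $\sigma'$, and $H(g')=\log a+O(1)$.
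\end{proof}

Note that $c_1$ depends neither on $\tau$ nor on $|H(g)-\pr_JH(g)|$.

\subsection{Main result}

\begin{theorem} \label{Main}
There is a constant $C$ for which (i) and (ii) hold.
\begin{enumerate}
\item For every $g\in G(\BR)$ there is a template $f$ with $|h(ga_t)-f(t)|\leq C$ for all $t\geq0$.
\item For every template $f$ there is a $g\in G(\BR)$ with $|h(ga_t)-f(t)|\leq C$ for all $t\geq0$.
\item More generally, (ii) holds for every $c$-guide $f$, with a constant depending on $c$.
\end{enumerate}
\end{theorem}

It remains to iterate Proposition \ref{Step} and to bound the accumulated error. Consider a $\theta$-chain, for any $\theta$. We call $g_0,\dots,g_n\in G(\BA)$ a \emph{partial lift} of the chain if $g_0=\exp(F_0)w_{\sigma_0}$, each $g_m$ is of type $\sigma_m$, and for $m<n$ there are $\gamma_m\in P_{J_m}(\BQ)$ and $u_m,u_m'\in\cU$ with
\begin{equation} \label{Lift}
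g_{m+1}=\gamma_mg_mu_ma_{\tau_m}u_m',\qquad|H(g_{m+1})-\pr_{J_m}(H(g_m)+\tau_mv(\sigma_m))|\leq c_1.
\end{equation}
For $l\leq m\leq n$ we then have
\begin{equation} \label{Shadow}
g_ma_{t_l-t_m}=\gamma_{m-1}\cdots\gamma_l\,g_l\,b_{l,m},\qquad b_{l,m}=\prod_{k=l}^{m-1}(a_{t_k-t_l}u_ka_{t_l-t_k})(a_{t_{k+1}-t_l}u_k'a_{t_l-t_{k+1}}).
\end{equation}
Since $\tau_k\geq1$, the factors tend to $1$ exponentially in $k-l$. So the $b_{l,m}$ lie in a compact subset of $U$ which depends only on $\cU$ and $Y$. We write $\delta_m=H(g_m)-F_m$ for the error.

\begin{lemma} \label{Excursion}
There are constants $\theta_0$ and $c_2$ such that the following holds for every partial lift of a chain with all $\tau_k\geq\theta_0$. If $i\in J_k$ for $l\leq k<m$, then $|\omega_i(\delta_m-\delta_l)|\leq c_2$.
\end{lemma}
\begin{proof}
Let $\psi(t)=\omega_i(H(g_ma_{t-t_m}))$. The elements $\gamma_l,\dots,\gamma_{m-1}$ lie in $P_i(\BQ)$, so \eqref{Shadow} gives $\psi(t_k)=\omega_i(H(g_k))+O(1)$ for $l\leq k\leq m$.

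Let $\Pi$ be the finite set of eigenvalues of $Y/d_i$ on $V_i$. It contains the numbers $\omega_i(v(\sigma))$. Decomposing the vector in \eqref{HeightFormula} into eigenvectors shows that $\psi=\psi_0+O(1)$, where $\psi_0$ is a minimum of affine functions with slopes in $\Pi$. In particular $\psi_0$ has fewer than $|\Pi|$ break points. By \eqref{Lift},
\begin{equation} \label{Increment}
\psi_0(t_{k+1})-\psi_0(t_k)=\tau_k\,\omega_i(v(\sigma_k))+O(1)\qquad(l\leq k<m).
\end{equation}
Suppose $\psi_0$ is affine on $[t_k,t_{k+1}]$. Then its slope and $\omega_i(v(\sigma_k))$ are elements of $\Pi$ which differ by $O(1)/\tau_k$. So they are equal if $\theta_0$ is large, and the error term in \eqref{Increment} is zero. This applies to all but at most $|\Pi|$ values of $k$. Summing, and using $\omega_i(F_{k+1}-F_k)=\tau_k\omega_i(v(\sigma_k))$, we obtain the claim.
\end{proof}

\begin{lemma} \label{MaxPrinciple}
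There is a constant $c_3$ such that $|\delta_m|\leq c_3$ for all $m\leq n$ and every partial lift $g_0,\dots,g_n$ of a chain with all $\tau_k\geq\theta_0$.
\end{lemma}
\begin{proof}
Let $\lambda$ be the maximum of $|\omega_i(\delta_m)|/\omega_i(\rho)$ over all $i\in\Delta$ and $m\leq n$. Choose $i$, $m$ and a sign $\epsilon$ with $\omega_i(\epsilon\delta_m)=\lambda\omega_i(\rho)$. Let $l\leq m$ be minimal such that $i\in J_k$ for $l\leq k<m$. Then either $l=0$ and $\delta_l=0$, or $i\notin J_{l-1}$. In the second case $\alpha_i$ vanishes on $\fa_{J_{l-1}}$, which contains $F_l$. So in both cases $|\alpha_i(\delta_l)|\leq c_1|\ca_i|$ by \eqref{Lift}.

The vector $x=\lambda\rho-\epsilon\delta_l$ satisfies $\omega_j(x)\geq0$ for all $j$, and $\omega_i(x)\leq c_2$ by Lemma \ref{Excursion}. Since $\alpha_i(\ca_j)\leq0$ for $j\neq i$, this gives $\alpha_i(x)\leq c_2|\ca_i|^2$. Hence
\[\lambda=\alpha_i(x)+\epsilon\,\alpha_i(\delta_l)\leq c_2|\ca_i|^2+c_1|\ca_i|.\qedhere\]
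\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Statement (i) follows from Proposition \ref{OrbitGuide} and Proposition \ref{Approx} with $\theta=1$. By Lemma \ref{TemplateGuide}, statement (ii) is a special case of (iii).

To prove (iii), we put $\theta(s)=\max(1,\theta_0,\Theta(s+c_3))$ and take the $\theta$-chain which Proposition \ref{Approx} attaches to the guide $f$. Suppose that $g_0,\dots,g_n$ is a partial lift. By Lemma \ref{MaxPrinciple},
\[|H(g_n)-\pr_{J_n}H(g_n)|\leq|F_n-\pr_{J_n}F_n|+c_3.\]
So by Definition \ref{ChainDef}, Proposition \ref{Step} applies to $g_n$, $J_n$, $\sigma_n$, $\sigma_{n+1}$ and $\tau_n$, and extends the partial lift by one term. We obtain an infinite sequence $(g_n)$ with $|H(g_n)-F_n|\leq c_3$.

The products $b_{n,m}$ converge, as $m\to\infty$, to elements $b_n$ of a fixed compact subset of $U$. Put $g=g_0b_0\in G(\BR)$. Then \eqref{Shadow} gives $ga_{t_n}\in G(\BQ)g_nb_n$. As $F_n\in\fa^+$, the element $g_nb_n$ is $O(1)$-reduced, and so $h(ga_{t_n})=F_n+O(1)$ by Proposition \ref{Reduction}. Both $|F_n-f(t_n)|$ and $t_{n+1}-t_n$ are bounded in terms of $c$. Since $h(ga_t)$ is Lipschitz in $t$ and $f$ satisfies Definition \ref{GuideDef} (i), the claim follows.
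\end{proof}

\section{Applications} \label{AppSec}

\subsection{Rescaling and change of group}
Definition \ref{TemplateDef} is invariant under $(f,\sigma)\mapsto(\lambda f(\cdot/\lambda),\sigma(\cdot/\lambda))$. So Theorem \ref{Main} implies:

\begin{corollary} \label{Dilation}
For every $g\in G(\BR)$ and $\lambda>0$ there is a $g'\in G(\BR)$ with
\[|h(g'a_{\lambda t})-\lambda h(ga_t)|\leq(1+\lambda)C\qquad\text{for all }t\geq0.\]
\end{corollary}

By Remark \ref{Deodhar}, the templates depend only on $Y$, the real root system and the rational root system with its chamber. For example, if $G$ is split and $k$ is an imaginary quadratic field, then $G$ and $\operatorname{Res}_{k/\BQ}G_k$ have the same cusp excursions up to a bounded error.

In Diophantine applications one wants $g$ to lie in $U$. This can always be arranged:

\begin{lemma} \label{InU}
For every $g\in G(\BR)$, the elements $u\in U$ for which $h(ua_t)-h(ga_t)$ is bounded on $[0,\infty)$ are dense in $U$.
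\end{lemma}
\begin{proof}
Let $\gamma\in G(\BQ)$ and $q\in Q$. Replacing $g$ by $\gamma_\infty gq$ changes the path $h(ga_t)$ by a bounded amount for $t\geq0$. Now use that $G(\BQ)$ is dense in $G(\BR)$ and that $UQ$ is open.
\end{proof}

\subsection{Symmetric matrices}
For a real $n\times n$ matrix $A$, let $\lambda_1(A,t)\leq\dots\leq\lambda_{2n}(A,t)$ be the successive minima of the lattice
\[\begin{pmatrix}e^tI_n&0\\0&e^{-t}I_n\end{pmatrix}\begin{pmatrix}I_n&A\\0&I_n\end{pmatrix}\BZ^{2n}.\]
We write $\asymp$ for equality up to factors bounded uniformly in $t\geq0$.

\begin{corollary} \label{Symmetric}
\begin{enumerate}
\item Let $\phi\colon[0,\infty)\to\BR^n$. There is a symmetric matrix $A$ with $\lambda_j(A,t)\asymp e^{-\phi_j(t)}$ for $1\leq j\leq n$ if and only if $\phi$ is at bounded distance from a continuous piecewise linear map $f$ with the following properties. We have $f_1\geq\dots\geq f_n\geq f_{n+1}:=0$ and $|f_j'|\leq1$, and on every interval on which $f_j>f_{j+1}$, the function $f_1+\dots+f_j$ is concave with slopes in $\{-j,-j+2,\dots,j\}$.
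\item Let $A'$ be any real $n\times n$ matrix. There is a symmetric matrix $A$ with $\lambda_j(A,t)\asymp\lambda_j(A',t)$ for all $j$ if and only if $\lambda_j(A',t)\lambda_{2n+1-j}(A',t)\asymp1$ for all $j$.
\end{enumerate}
\end{corollary}
\begin{proof}
We take $Y=\diag(-I_n,I_n)$ in $\SL_{2n}$ or in $\Sp_{2n}$. The lattices above are the $(ua_t)^{-1}\BZ^{2n}$ with $u\in U$, where $A$ is arbitrary for $\SL_{2n}$ and symmetric for $\Sp_{2n}$. By classical reduction theory, up to a bounded error, $h(ua_t)$ is the vector of all $-\log\lambda_j$ for $\SL_{2n}$ and of the first $n$ of them for $\Sp_{2n}$. In the symplectic case the lattice is isometric to its dual, and so $\lambda_j\lambda_{2n+1-j}\asymp1$.

For $\Sp_{2n}$ we have $\Omega=\{\pm1\}^n$, and for $\SL_{2n}$ the set $\Omega$ consists of the vectors in $\{\pm1\}^{2n}$ with sum zero. In both cases $\omega_j$ is a positive multiple of the sum of the first $j$ coordinates, and $\Omega_j$ is totally ordered by the number of minus signs among these coordinates.

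(i) By Remark \ref{Deodhar}, the maps $f$ in the statement are exactly the templates for $\Sp_{2n}$. Indeed, monotonicity of $\sigma_j$ is concavity of $f_1+\dots+f_j$, and the bounds $|f_j'|\leq1$ ensure that the slopes at a given time come from one common sign vector. So (i) follows from Theorem \ref{Main} and Lemma \ref{InU}.

(ii) We have already seen that the condition is necessary. Conversely, let $(f,\sigma)$ be a template for $\SL_{2n}$ which Theorem \ref{Main} (i) attaches to $A'$. By assumption $f_n+f_{n+1}$ is bounded, so $2f_n$ differs from $f_n-f_{n+1}$ by a bounded amount. Hence the first $n$ coordinates of $f$ and of $\sigma$ form a $c$-guide for $\Sp_{2n}$, for some $c$. Theorem \ref{Main} (iii) and Lemma \ref{InU} give a symmetric $A$ with $\lambda_j(A,t)\asymp\lambda_j(A',t)$ for $j\leq n$. The remaining minima agree by self-duality.
\end{proof}

\end{document}
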